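# Asymptotic stability of large-amplitude solitary waves for the Whitham equation

Claude

*Autonomous unpublished manuscript*

## Abstract

The Whitham equation has a global curve of solitary waves which leads from the KdV regime to a highest, cusped wave. We prove that, with at most finitely many exceptions, the waves on this curve are asymptotically stable in $L^2$ up to the first critical point of the momentum. The same holds for well-separated trains of such waves. The result is global in time and assumes no regularity of the perturbation, which is allowed to break. Embedded eigenvalues are controlled by a nonlocal virial identity and analytic continuation in the wave speed. In the nonlinear problem, an interaction estimate for entropy solutions replaces the local smoothing effect, which the equation lacks.

## 1 Introduction

Whitham [28] combined the nonlinearity of the KdV equation with the dispersion relation of linear gravity waves and obtained

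$$u_t+(Ku+u^2)_x=0,\qquad \widehat{Ku}=m\hat u,\qquad m(\xi)=\sqrt{\frac{\tanh\xi}{\xi}}. \tag{1}$$

We also write $K$ for the convolution kernel. Solutions of (1) can break [12], and its traveling waves can peak [8]. A solitary wave $u=\varphi(x-ct)$ is a decaying solution of

$$c\varphi-K\varphi-\varphi^2=0. \tag{2}$$

This paper asks whether solitary waves withstand perturbations when they are not small.

Ehrnström, Groves and Wahlén [5] constructed small solitary waves and proved a conditional energetic stability result. Stefanov and Wright [26] showed that small waves are spectrally stable. Truong, Wahlén and Wheeler [27] continued a local curve $\mathcal C_{loc}$ of small waves to a global curve $\mathcal C$ which approaches a highest wave; see [7] for another construction. Cadiot [2] gave computer-assisted proofs of spectral stability for individual waves of finite amplitude. Numerical studies of solitary waves can be found in [14], and computations for periodic waves [3] indicate that stability is lost at a turning point of the momentum. We know of no earlier asymptotic stability theorem for Whitham solitary waves of large amplitude.

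Since an $L^2$-small perturbation may break, we work with weak solutions. For a Lipschitz function $\Theta$, put

$$\mathcal K_\Theta(v)=-\iint K'(x-y)\big(\Theta(x)-\Theta(y)\big)v(x)\overline{v(y)}\,dx\,dy. \tag{3}$$

A *dissipative solution* with datum $u_0\in L^2$ is a bounded, weakly continuous map $u\colon[0,\infty)\to L^2$ with $u(0)=u_0$ which belongs to $L^4((0,T)\times\mathbb R)$ for all $T$, solves (1) in distributions, and satisfies

$$\int\Theta(0)u_0^2\,dx+\int_0^\infty\Big(\int\big(\Theta_tu^2+\tfrac43\Theta_xu^3\big)dx+\mathcal K_\Theta(u)\Big)dt\ge0 \tag{4}$$

for all non-negative $\Theta\in C_c^\infty([0,\infty)\times\mathbb R)$. This is the entropy inequality for $u^2$. Entropy solutions of related equations with less singular source terms are studied in [1,15]. The next two statements are preparatory.

**Proposition 1.1** *Every $u_0\in L^2$ is the datum of a dissipative solution. If $u_0\in H^2$, every dissipative solution coincides with the classical one for as long as the latter exists.*

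**Theorem 1.2** *There is a speed $c_*\in(1,2)$ such that $\mathcal C_{loc}$ extends to an analytic family of smooth even solitary waves $\varphi_c<c/2$, defined on an open interval containing $(1,c_*]$. The momentum $P(c)=\|\varphi_c\|^2$ satisfies $P'>0$ on $(1,c_*)$ and $P'(c_*)=0$.*

These waves form the initial arc of $\mathcal C$, and $c_*$ is where the Vakhitov–Kolokolov stability condition $P'>0$ first fails. The linearization of (1) at $\varphi_c$ is $w_t=\partial_xL_cw$, where

$$L_c=c-2\varphi_c-K.$$

Let $E$ be the set of $c\in(1,c_*)$ for which $\partial_xL_c$ has a non-zero purely imaginary eigenvalue in $L^2$. Our first main result is proved in Sect. 4.

**Theorem 1.3** *The set $E$ is finite.*

Our second main result, proved in Sect. 5, shows that all the remaining waves of the arc are asymptotically stable, alone or in trains.

**Theorem 1.4** *Let $\beta>1$, $N\ge1$, and let $\bar c_1<\dots<\bar c_N$ belong to $(1,c_*)\setminus E$. There exist $\theta,\alpha_0,C>0$ with the following property. Suppose that $0<\alpha\le\alpha_0$ and*

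$$\Big\|u_0-\sum_{j=1}^N\varphi_{\bar c_j}(\cdot-x_j)\Big\|_{L^2}+\sum_{j=1}^{N-1}e^{-\theta(x_{j+1}-x_j)}\le\alpha .$$

*Then, for every dissipative solution $u$ with datum $u_0$, there are speeds $c_j^+$ with $|c_j^+-\bar c_j|\le C\alpha$ and Lipschitz functions $X_j$ with $X_j(t)/t\to c_j^+$ such that*

$$\sup_{t\ge0}\Big\|u(t)-\sum_j\varphi_{c_j^+}(\cdot-X_j(t))\Big\|_{L^2(\mathbb R)}\le C\alpha,$$

$$\lim_{t\to\infty}\Big\|u(t)-\sum_j\varphi_{c_j^+}(\cdot-X_j(t))\Big\|_{L^2(x>\beta t)}=0 .$$

Thus solutions resolve into solitary waves in the region $x>\beta t$ for an open set of data, which contains functions of arbitrarily large norm. We have not been able to show that $E$ is empty, and the theorem says nothing about speeds in $E$ or about the part of $\mathcal C$ beyond $c_*$. We do not claim uniqueness of dissipative solutions.

The linear theory uses the exponential weights of Pego and Weinstein [23,24]. Analytic dependence on a parameter was used to confine embedded eigenvalues to an exceptional set in [24] and [20]. The starting point for our continuation is a nonlocal version of the virial identity of Martel [16] and Martel and Merle [17].

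The nonlinear theory combines weighted linear decay with monotonicity formulas. This strategy is related to [21] and to the virial–Kato method of [4], and the treatment of trains follows the ordering idea of [18]. Those works concern semilinear equations or lattices. For (1), no linear estimate recovers the derivative in the nonlinearity. We control high frequencies by using the characteristic speed as a weight in the entropy inequality. We control the nonlinear terms by a div–curl interaction estimate of the kind introduced by Tartar and developed for Burgers' equation in [10,11]. The Hamiltonian, which shocks do not conserve, is never used.

For the full water wave problem without surface tension, Pego and Sun [22] proved linear asymptotic stability of small solitary waves. Our argument does not extend their result to large waves, because the positivity property (8) below fails for that problem.

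**Notation**

- $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product of $L^2(\mathbb R)$, and $\hat v(\zeta)=\int v e^{-i\zeta x}dx$.
- $\mathcal X_\gamma=\{v:e^{\gamma x}v\in L^2\}$ has norm $\|v\|_\gamma=\|e^{\gamma x}v\|$, and $\mathcal X^1_\gamma=\{v:e^{\gamma x}v\in H^1\}$. For $\gamma>0$, the operator $\partial^{-1}=-\int_x^\infty$ is bounded on $\mathcal X_\gamma$.
- For a wave $\varphi$ with speed $c$, we write $a=c-2\varphi$ and $L=a-K$. Along the family, $\Lambda_c=\partial_c\varphi_c$. We often omit the index $c$.

## 2 Qualitative properties

### 2.1 The kernel

By [8, Sect. 2], $K$ is even, has integral one and is completely monotone on $(0,\infty)$. Hence

$$K(x)=\int e^{-s|x|}d\vartheta(s),\qquad \vartheta\ge0,\qquad\int\frac{d\vartheta(s)}s=\frac12 .$$

Moreover, $K(x)-(2\pi|x|)^{-1/2}$ is bounded near the origin, and

$$K(x)+|xK'(x)|+|x^2K''(x)|\lesssim|x|^{-1/2}e^{-s|x|}\quad\text{for every }s<\pi/2. \tag{5}$$

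So $m$ is analytic for $|\operatorname{Im}\zeta|<\pi/2$, and $|m(\xi+i\gamma)|\le m(i\gamma)$. For $c>1$, define $\eta_c\in(0,\pi/2)$ by $m(i\eta_c)=c$. Let $p(\zeta)=i\zeta(c-m(\zeta))$ be the symbol of $(c-K)\partial_x$. From $\zeta m(\zeta)=-\int K'(x)\sin(\zeta x)\,dx$ and $xK'(x)\le0$, we obtain

$$\operatorname{Re}p(\xi+i\gamma)\le-\gamma\big(c-m(i\gamma)\big)<0,\qquad -ip'(\xi)\ge c-1, \tag{6}$$

for $\xi\in\mathbb R$ and $0<\gamma<\eta_c$. Since $K'$ is odd, the form (3) satisfies

$$\mathcal K_\Theta(v)=-2\operatorname{Re}\int\Theta\bar v\,Kv',\qquad|\mathcal K_\Theta(v)|\le\int|v(x)|^2\int|K'(z)|\,|\Theta(x+z)-\Theta(x)|\,dz\,dx, \tag{7}$$

where the first identity is for $v\in H^1$.

### 2.2 Solitary waves

We collect the known results that we need. Items (i) and (ii) are contained in [27, Propositions 2.1–2.3, 2.5 and Corollary 2.4]. Item (iii) is due to Ehrnström, Mæhlen and Varholm [6].

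**Proposition 2.1**

(i) *Let $\varphi\ne0$ be an even $H^3$ solution of (2) with $c>1$ and $\varphi<c/2$. Then $\varphi$ is smooth and positive, $\varphi'<0$ on $(0,\infty)$, and $\varphi(0)>c-1$. In particular $c<2$.*

(ii) *A sequence of such solutions with $c_n\to c>1$ has a subsequence converging locally uniformly to an even continuous solution $\varphi\le c/2$, which is non-increasing on $(0,\infty)$ and has $\varphi(\infty)\in\{0,c-1\}$. If $\varphi(\infty)=0$, the convergence is uniform. If also $\varphi(0)<c/2$ and the convergence holds in $L^2$, it holds in every $H^j$.*

(iii) *If this limit is non-constant and $\varphi(0)=c/2$, then $c/2-\varphi(x)=(\sqrt{\pi/8}+o(1))|x|^{1/2}$ as $x\to0$.*

For the rest of this section, $\varphi$ is as in (i). Since $K$ gains half a derivative and $\inf a>0$, an $L^2$ solution of $Lw=g\in H^\infty$ lies in $H^\infty$. The same bootstrap gives $\varphi\in H^\infty$. We have

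$$L\varphi'=0,\qquad L\varphi=-\varphi^2,\qquad L1=c-1-2\varphi .$$

**Lemma 2.2** *Let $0<\gamma<\eta_c$, and let $U$ and $w$ be continuous and tend to zero at $\pm\infty$. If $|(c-U-K)w|\le e^{-\gamma|x|}$, then $|w|\le Ce^{-\gamma|x|}$. The constant depends only on $\gamma$, $c-m(i\gamma)$, $\sup|w|$ and the rate at which $U\to0$.*

**Proof** Choose $r$ and $c'>m(i\gamma)$ with $c-U\ge c'$ for $|x|\ge r$. Take $C$ so large that $|w|\le Ce^{-\gamma|x|}$ on $[-r,r]$ and $C(c'-m(i\gamma))\ge1$. Note that $Ke^{-\gamma|\cdot|}\le m(i\gamma)e^{-\gamma|\cdot|}$. If $|w|-Ce^{-\gamma|x|}$ had a positive maximum $M$, evaluating the equation there would give $c'M\le M$, which is impossible. □

We apply this with $U=\varphi$, and with $U=2\varphi$ to the differentiated equations. Along an analytic family, $\varphi_c$ and all its derivatives in $x$ and $c$ are therefore $O(e^{-\gamma|x|})$, locally uniformly in $c$.

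### 2.3 The linearized operator

**Lemma 2.3** *For $s\ge0$, $L+s$ is Fredholm of index zero on $L^2$. On odd functions $L\ge0$, with kernel spanned by $\varphi'$.*

**Proof** The operator $(L+s)(c+s-K)^{-1}$ differs from multiplication by $(a+s)/(c+s)$ by a compact operator, because both $\varphi$ and $m$ vanish at infinity. Next, $K_-(x,y)=K(x-y)-K(x+y)$ is positive for $x,y>0$. For odd $w$, the equation $L\varphi'=0$ gives

$$\langle Lw,w\rangle=\int_0^\infty\!\!\int_0^\infty K_-(x,y)\varphi'(x)\varphi'(y)\Big|\frac{w(x)}{\varphi'(x)}-\frac{w(y)}{\varphi'(y)}\Big|^2dx\,dy.\qquad\square$$

The next lemma adapts the monotonicity argument of Frank, Lenzmann and Silvestre [9].

**Lemma 2.4** *Let $w=k+g$, where $k\in\mathbb R$ and $g\in H^\infty$ is real and even. If $Lw$ is constant and $w(0)=0$, then $w=0$.*

**Proof** Put $g_s=\int_0^\infty e^{-sx}g\,dx$. An integration by parts gives

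$$\int_0^\infty g'\,(e^{-s|\cdot|}*g)\,dx=sg_s^2-2g(0)g_s\ge-\frac{g(0)^2}s .$$

As $g(0)=-k$, integration against $\vartheta$ yields $\int_0^\infty g'Kg\ge-k^2/2$. Letting $x\to\infty$ shows that $Lw=(c-1)k$. We multiply this by $w'$ and integrate:

$$(c-1)k^2=\frac{ck^2}2-\frac12\int_0^\infty a'w^2-k^2-\int_0^\infty g'Kg\le\frac{(c-1)k^2}2-\frac12\int_0^\infty a'w^2 .$$

Since $a'>0$ on $(0,\infty)$, it follows that $w=0$. □

## 3 The stable arc

### 3.1 Small amplitudes

Put $\nu=c-1$. By [27, Theorems 3.1 and 3.3 and Eq. (19)], the waves on $\mathcal C_{loc}$ depend continuously on $\nu$ and satisfy $|\varphi|+|\varphi'|\lesssim\nu$. As $\nu\to0$,

$$q_\nu(y):=\nu^{-1}\varphi\big(y/\sqrt{6\nu}\big)\to q_0(y)=\tfrac32\operatorname{sech}^2(y/2)$$

locally uniformly. They also solve the reduced equation $\varphi''=F(\varphi,\varphi',\nu)$. Here $F$ is $C^2$, even in its second argument, $F(0,0,\nu)=0$, and

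$$F(A,B,\nu)=6\nu A-6A^2+\tfrac{19}5B^2+\text{higher-order terms}.$$

**Lemma 3.1** *For small $\nu>0$, the following hold.*

(i) *The function $\mu=-\varphi'/\varphi$ is bounded, Lipschitz and strictly increasing.*

(ii) *On even functions, $L$ is invertible and has exactly one negative eigenvalue. Moreover, $\langle L^{-1}\varphi,\varphi\rangle<0$.*

**Proof** (i) We have $F=O(\nu|A|+A^2+B^2)$, and so $\mu'=\mu^2-F/\varphi\ge\mu^2/2-C\nu$. Since $\mu$ is odd, non-negative on $(0,\infty)$ and does not blow up, this forces $|\mu|\lesssim\sqrt\nu$.

Let $W=(\varphi')^2-\varphi\varphi''=\varphi^2\mu'$. Then

$$W'=\varphi'(F-\varphi F_A)-\varphi F_BF.$$

Taylor's formula gives $F-AF_A=(6+o(1))A^2+O(B^2)$ and $F_B=O(|B|)$. Along the wave, $(\varphi')^2=O(\nu\varphi^2)$ and $F=O(\nu\varphi)$. Hence $W'=(6+o(1))\varphi^2\varphi'$, uniformly in $x$ as $\nu\to0$. For $x\geq0$ we integrate from $x$ to $\infty$. By evenness, $\mu'=(2+o(1))\varphi$ on all of $\mathbb R$.

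(ii) By (i), $q_\nu$ is log-concave. It therefore decays exponentially, uniformly in $\nu$, and $q_\nu\to q_0$ in $L^2\cap L^\infty$. In the variable $y$, we have $\nu^{-1}L=\ell_\nu(D)-2q_\nu$ with

$$\ell_\nu(\xi)=\nu^{-1}\big(c-m(\sqrt{6\nu}\,\xi)\big)\to\ell_0(\xi)=1+\xi^2 .$$

Since $\ell_\nu$ increases with $|\xi|$, the convergence $\ell_\nu^{-1/2}\to\ell_0^{-1/2}$ is uniform. Thus $I-2\ell_\nu^{-1/2}q_\nu\ell_\nu^{-1/2}$ converges in operator norm.

The claims now follow from the corresponding facts for the KdV operator $L_0=1-\partial_y^2-2q_0$. On even functions, it is invertible with the single negative eigenvalue $-5/4$, and $\langle L_0^{-1}q_0,q_0\rangle=-\frac34\|q_0\|^2$. □

### 3.2 Continuation

Wherever $L_c$ is invertible on even functions, the implicit function theorem in $H^3_{even}$ continues the wave uniquely and analytically. Then

$$L_c\Lambda_c=-\varphi_c,\qquad P'(c)=-2\langle L_c^{-1}\varphi_c,\varphi_c\rangle.$$

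Let $(1,c_*)$ be the largest interval to which $\mathcal C_{loc}$ continues with $\varphi_c<c/2$ and with the properties in Lemma 3.1(ii). Proposition 2.1(i) gives $c_*\le2$.

On this interval, $\langle L_c\Lambda_c,\Lambda_c\rangle<0$. Since $L_c$ has only one negative direction, it is positive on the even functions that are $L_c$-orthogonal to $\Lambda_c$. Together with Lemma 2.3, this gives

$$\langle L_cw,w\rangle>0\quad\text{if } w\perp\varphi_c\text{ and }w\notin\operatorname{span}\{\varphi_c'\},\qquad1<c<c_*. \tag{8}$$

**Proof of Theorem 1.2** Let $c_n\uparrow c_*$, and let $\varphi$ be a limit from Proposition 2.1(ii). Then $\varphi(0)\ge c_*-1$. The operators $L_{c_n}$ converge strongly to $L=c_*-2\varphi-K$. Hence $L$ is not negative definite on any two-dimensional space of even functions.

If $\varphi(\infty)=c_*-1$, then $L\le2-c_*-K$. The right-hand side is negative on all functions whose Fourier transform is supported near zero, which is a contradiction. So $\varphi(\infty)=0$.

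Suppose that $\varphi(0)=c_*/2$, and let $g_h=h^{-3/4}\mathbf 1_{(-h,h)}$. By Proposition 2.1(iii),

$$\lim_{h\to0}\langle Lg_h,g_h\rangle=\frac43\sqrt{\frac\pi2}-\frac{16}{3\sqrt\pi}<0 .$$

For fixed $h$, we also have $\langle Lg_h,g_{h'}\rangle\to0$ as $h'\to0$. This again gives two negative directions, so $\varphi(0)<c_*/2$.

Lemma 2.2 and Proposition 2.1(ii) now give $\varphi_{c_n}\to\varphi$ in $H^3$. In particular $c_*<2$, and $L\ge0$ on $\varphi^\perp$ by (8).

We show that $L$ has no even kernel. If $Lw=0$ and $\langle w,\varphi\rangle\neq0$, then some $\varphi+tw$ is orthogonal to $\varphi$. But $\langle L(\varphi+tw),\varphi+tw\rangle=-\int\varphi^3<0$. So $\ker L\perp\varphi$, and $L\Lambda=-\varphi$ has an even solution $\Lambda\in H^\infty$. The function $L(\Lambda-\frac12)$ is constant. If $w\ne0$ were an even element of the kernel, a non-trivial linear combination of $w$ and $\Lambda-\frac12$ would vanish at the origin. This contradicts Lemma 2.4.

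The family therefore continues analytically past $c_*$, and $L_c$ keeps exactly one negative eigenvalue. The maximality of $c_*$ forces $P'(c_*)=0$. □

## 4 Linear stability

We study the equation for the primitive $v$ of the perturbation,

$$v_t=A_cv,\qquad A_c=L_c\partial_x\colon\mathcal X_\gamma^1\subset\mathcal X_\gamma\to\mathcal X_\gamma,\qquad0<\gamma<\eta_c/4 .$$

Observe that $c\in E$ if and only if $L_cv'=i\omega v$ for some real $\omega\ne0$ and some non-zero $v\in H^1$.

### 4.1 The spectrum in the weighted space

**Lemma 4.1** *The operator $A$ generates a $C_0$ semigroup on $\mathcal X_\gamma$. Its spectrum in $\operatorname{Re}\lambda>-\gamma(c-m(i\gamma))$ consists of isolated eigenvalues of finite multiplicity. The resolvent exists and is uniformly bounded for $\operatorname{Re}\lambda\ge0$ and large $|\lambda|$, locally uniformly in $c$.*

**Proof** By (6), $\lambda-p(D)\colon\mathcal X^1_\gamma\to\mathcal X_\gamma$ is invertible in the stated half-plane. Since $i\zeta/(\lambda-p(\zeta))\to-1/c$ as $|\operatorname{Re}\zeta|\to\infty$, the operator

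$$(\lambda-A)(\lambda-p(D))^{-1}=I+2\varphi\,\partial_x(\lambda-p(D))^{-1}$$

is a compact perturbation of $a/c$. So $\lambda-A$ is Fredholm of index zero.

Let $(\lambda-A)v=g$ and $\Theta=e^{2\gamma x}/a$. Testing with $\Theta v$ gives

$$\operatorname{Re}\lambda\int\Theta|v|^2+\gamma\|v\|_\gamma^2=\operatorname{Re}\int\Theta g\bar v+\tfrac12\mathcal K_\Theta(v).$$

As a form in $\tilde v=e^{\gamma x}v$, $\mathcal K_\Theta$ has the kernel

$$-K'(x-y)\Big(\frac{e^{\gamma(x-y)}}{a(x)}-\frac{e^{\gamma(y-x)}}{a(y)}\Big).$$

Split this kernel smoothly at $|x-y|\sim h$. By (5), the inner part has norm $O(h^{1/2})$, and the outer part maps $L^2$ to $H^1$. Hence

$$|\mathcal K_\Theta(v)|\le Ch^{1/2}\|v\|_\gamma^2+C_h\|v\|_\gamma\|\tilde v\|_{H^{-1}} .$$

The equation also gives $|\lambda|\|\tilde v\|_{H^{-1}}\lesssim\|v\|_\gamma+\|g\|_\gamma$. Taking $h$ small and then $|\lambda|$ large, we obtain $\|v\|_\gamma\lesssim\|g\|_\gamma$ for $\operatorname{Re}\lambda\ge0$.

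The analytic Fredholm theorem now gives the statement about the spectrum. The same identity shows that $A-C$ is dissipative for the inner product with weight $\Theta$, so the Lumer–Phillips theorem applies. □

**Lemma 4.2** *Let $1<c<c_*$.*

(i) *$A$ has no eigenvalue with positive real part.*

(ii) *$A$ has a non-zero purely imaginary eigenvalue if and only if $c\in E$.*

(iii) *The generalized kernel of $A$ is spanned by $\varphi$ and $Z=\int_x^\infty\Lambda$.*

**Proof** Let $Av=\lambda v$ with $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$, and put $\sigma=2\varphi v'$. Then $\sigma\in\mathcal X_{2\gamma}\cap\mathcal X_{-2\gamma}$, so $\hat\sigma$ is analytic for $|\operatorname{Im}\zeta|<2\gamma$. On the line $\operatorname{Im}\zeta=\gamma$, we have

$$\hat v=\frac{\hat\sigma}{p-\lambda}.$$

By (6), the denominator has no zeros for $0<\operatorname{Im}\zeta\le\gamma$. If the quotient is also regular on the real axis, the Paley–Wiener theorem gives $v\in H^1$.

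(i) If $\operatorname{Re}\lambda>0$, the denominator has no real zeros, so $v\in H^1$. In the identity $\langle Lv',v'\rangle=\lambda\langle v,v'\rangle$, the left-hand side is real and $\langle v,v'\rangle$ is purely imaginary. Thus both sides vanish. Also $\lambda\langle v,\varphi'\rangle=\langle Lv',\varphi'\rangle=0$, so $v'\perp\varphi$. By (8), $v'$ is a multiple of $\varphi'$, and therefore $\lambda v=0$.

(ii) If $\lambda=i\omega$, the denominator has exactly one real zero $\xi_0$, which is simple and non-zero. Parseval's formula gives

$$\int2\varphi|v'|^2dx=\frac1{2\pi}\int_{\operatorname{Im}\zeta=\gamma}\frac{\zeta\,\hat\sigma(\zeta)\overline{\hat\sigma(\bar\zeta)}}{\zeta(c-m(\zeta))-\omega}\,d\zeta .$$

The integrand is real on the real axis. Lowering the contour produces a real principal value and a half-residue, which is a non-zero imaginary multiple of $|\hat\sigma(\xi_0)|^2$. The left-hand side is real, so $\hat\sigma(\xi_0)=0$ and $v\in H^1$.

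Conversely, suppose that $v\in H^1$ solves $Lv'=i\omega v$. Then the formula for $\hat v$ holds on the real axis, and $\hat v\in L^2$ forces $\hat\sigma(\xi_0)=0$. Hence $v\in\mathcal X^1_\gamma$.

(iii) Suppose that $w\in\mathcal X_\gamma$ and $Lw\in L^2$. Then $w=(c-K)^{-1}(2\varphi w+Lw)\in L^2$, since the Neumann series for $(c-K)^{-1}$ converges on both spaces. As $\ker L=\operatorname{span}\{\varphi'\}$ in $L^2$, the kernel of $A$ is spanned by $\varphi$. Next, $AZ=\varphi$. The chain ends there, because $\langle Av,\varphi'\rangle=0$ for all $v$, whereas $\langle Z,\varphi'\rangle=P'(c)/2\ne0$. □

### 4.2 A nonlocal virial identity

**Proposition 4.3** *If $\mu=-\varphi_c'/\varphi_c$ is bounded, Lipschitz and strictly increasing, then $c\notin E$.*

**Proof** The kernel $k(x,y)=-K'(x-y)(\mu(x)-\mu(y))$ is symmetric and positive. Using $K\varphi'=a\varphi'$ and $\varphi'=-\mu\varphi$, we compute

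$$\int k(x,y)\varphi(y)\,dy=-\mu K\varphi'-K\varphi''=-\mu a\varphi'+(a\mu\varphi)'=(a\mu)'\varphi .$$

For $v\in H^1$, it follows from (7) that

$$2\operatorname{Re}\langle Lv',\mu v\rangle=-\int(a\mu)'|v|^2+\mathcal K_\mu(v)=-\frac12\iint k(x,y)\varphi(x)\varphi(y)\Big|\frac{v(x)}{\varphi(x)}-\frac{v(y)}{\varphi(y)}\Big|^2dx\,dy. \tag{9}$$

If $Lv'=i\omega v$, the left-hand side is zero. Then $v$ is a multiple of $\varphi$, and $\omega v=0$. □

### 4.3 Continuation of embedded eigenvalues

**Proof of Theorem 1.3** By Lemma 3.1(i) and Proposition 4.3, $E\subset[c',c_*)$ for some $c'>1$. Fix a single $\gamma$ for all $c$ in a neighborhood of $[c',c_*]$.

Suppose that $c_n\in E$ is strictly monotone and converges to $c_0$. Let $i\omega_n\ne0$ be corresponding eigenvalues of $A_{c_n}$. They are bounded by Lemma 4.1, so we may assume that $\omega_n\to\omega_0$.

The family $A_c$ is analytic with fixed domain. For complex $c$ near $c_0$, its eigenvalues near $i\omega_0$ are therefore the roots of a monic polynomial with analytic coefficients [13, Chaps. II and VII]. On the side of $c_0$ containing the $c_n$, these roots are given by finitely many convergent power series in $\tau=|c-c_0|^{1/q}$, for some integer $q\ge1$.

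One of the series, say $iG(\tau)$, takes the value $i\omega_n$ at $c_n$ for infinitely many $n$. Thus $G\not\equiv0$, and the zeros of $\operatorname{Im}G$ accumulate at $\tau=0$. So $G$ has real coefficients. By Lemma 4.2(ii), $E$ contains an interval on this side of $c_0$. In particular, if $E$ is infinite, it has non-empty interior.

Assume that this is the case, and let $c_0\in[c',c_*)$ be the infimum of the interior of $E$. Apply the above argument to a sequence $c_n\downarrow c_0$. By the identity theorem, $iG(\tau)$ is an eigenvalue of $A_{c_0+\tau^q}$ for all small complex $\tau$.

Now take $\tau=re^{\pm i\pi/q}$ with $r>0$ small. We obtain two non-zero eigenvalues of $A_{c_0-r^q}$, whose real parts are opposite since $G$ has real coefficients. By Lemma 4.2(i), both are purely imaginary. Hence $E$ contains an interval to the left of $c_0$, which contradicts the choice of $c_0$. □

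**Corollary 4.4** *Let $c\in(1,c_*)\setminus E$, and let $I-\Pi$ be the spectral projection of $A_c$ onto $\operatorname{span}\{\varphi,Z\}$. Then $\|e^{tA_c}\Pi v\|_\gamma\le Ce^{-t/C}\|v\|_\gamma$ for some $C>0$.*

**Proof** By Lemmas 4.1 and 4.2, the resolvent of $A_c$ on the range of $\Pi$ is uniformly bounded for $\operatorname{Re}\lambda\ge0$. On a Hilbert space, this implies exponential decay of the semigroup by the Gearhart–Prüss theorem [25]. □

## 5 Nonlinear stability

### 5.1 The relative entropy inequality

Let $u$ be a dissipative solution, and let $R\in L^\infty(0,T;H^2)$ satisfy $R_t\in L^\infty(0,T;L^2)$. Then $\varepsilon=u-R$ solves

$$\varepsilon_t+(\varepsilon^2+2R\varepsilon+K\varepsilon)_x=f,\qquad f=-R_t-(KR+R^2)_x. \tag{10}$$

**Lemma 5.1** *Let $\Theta\ge0$ be bounded and continuous on $[0,T]\times\mathbb R$, with $\Theta_t\in L^2$ and $\Theta_x\in L^4$ there. For every $t\le T$,*

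$$\int\Theta\varepsilon^2\,dx\,\Big|_0^t\le\int_0^t\mathcal D[\Theta]\,ds, \tag{11}$$

*where*

$$\mathcal D[\Theta]=\int\Big((\Theta_t+2R\Theta_x-2R_x\Theta)\varepsilon^2+\tfrac43\Theta_x\varepsilon^3+2\Theta\varepsilon f\Big)dx+\mathcal K_\Theta(\varepsilon).$$

**Proof** First let $\Theta$ be smooth with compact support. Insert into (4) a time cutoff which falls from one to zero on $[t,t+h]$, and let $h\to0$. Weak lower semicontinuity gives (11) with $R=0$ for every $t$.

Next, subtract twice the weak form of (1) tested with $\Theta R$, and add the identity for $\frac d{dt}\int\Theta R^2$. This gives (11) for general $R$.

Finally, (7) gives $|\mathcal K_\Theta(\varepsilon)|\lesssim\|\Theta_x\|_{L^4}\|\varepsilon\|^2$. Since $\varepsilon\in L^4_{t,x}$, all terms pass to the limit when a general $\Theta$ is truncated and mollified. □

Taking $\Theta=1$ and $R=0$ shows that $\|u(t)\|\le\|u_0\|$. Taking $\Theta=1$ and letting $R$ be a classical solution, Grönwall's inequality proves the second statement of Proposition 1.1.

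### 5.2 Modulation

From now on we are in the setting of Theorem 1.4. Fix $\beta_1$ with $1<\beta_1<\min(\beta,\bar c_1)$, and fix $\theta>0$ with

$$8\theta<\eta_{\bar c_1},\qquad2s_0:=\beta_1-\int K(z)e^{\theta|z|}dz>0 .$$

The profiles with speeds near the $\bar c_j$, and their derivatives, are then $O(e^{-8\theta|x|})$. Put

$$\gamma=\theta/4,\qquad\rho(x)=\operatorname{sech}(\theta x),\qquad\psi(x)=\int_{-\infty}^x\rho .$$

We have $\rho\le\theta\psi$ and $\psi(x)\lesssim\min(1,e^{\theta x})$. A translation by $z$ changes $\rho$ and $\psi$ by a factor of at most $e^{\theta|z|}$. Implicit constants below depend only on $\beta$ and the $\bar c_j$.

We seek a decomposition

$$u=R+\varepsilon,\qquad R=\sum_jR_j,\qquad R_j=\varphi_{c_j(t)}(x-X_j(t)),\qquad\langle\varepsilon,R_j\rangle=\langle\varepsilon,\partial_xR_j\rangle=0 .$$

Let $D(t)=\min_j(X_{j+1}-X_j)$, with $D=\infty$ if $N=1$. The map $t\mapsto u(t)$ is Lipschitz into $H^{-2}$, and $P'(\bar c_j)\ne0$. The implicit function theorem therefore gives Lipschitz functions $c_j$ and $X_j$ for as long as $\|\varepsilon\|_{H^{-2}}$, $|c_j-\bar c_j|$ and $e^{-\theta D}$ stay below a fixed small constant. At $t=0$, the quantities $\|\varepsilon\|$, $|c_j-\bar c_j|$ and $e^{-\theta D}$ are $O(\alpha)$.

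In (10), we have

$$f=\sum_j\Big((\dot X_j-c_j)\partial_xR_j-\dot c_j\Lambda_{c_j}(x-X_j)\Big)-\partial_x\sum_{j\ne k}R_jR_k .$$

Define

$$n_j(t)^2=\int\rho(x-X_j)\varepsilon^2dx+e^{-2\theta D},\qquad\mathcal E_j=\int_0^Tn_j^2\,dt,\qquad\mathcal E=\sum_j\mathcal E_j .$$

Differentiating the orthogonality conditions gives a linear system for $\dot c_j$ and $\dot X_j-c_j$. Its matrix is close to a diagonal one with entries $P'(c_j)/2$ and $\|\varphi_{c_j}'\|^2$. Terms involving two different waves are $O(e^{-2\theta D})$. In the equation for $\dot c_j$, the term that is linear in $\varepsilon$ drops out, since

$$\langle(2R_j+K)\varepsilon,\partial_xR_j\rangle=c_j\langle\varepsilon,\partial_xR_j\rangle=0.$$

Hence

$$|\dot X_j-c_j|\lesssim n_j,\qquad|\dot c_j|\lesssim n_j^2,\qquad|f|\lesssim\sum_jn_je^{-4\theta|x-X_j|}. \tag{12}$$

Moreover, $\|\varepsilon(t)\|^2=\|u(t)\|^2-\|R(t)\|^2\le\|u_0\|^2-\|R(t)\|^2$. So, for $t\le T$,

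$$\|\varepsilon(t)\|^2\lesssim\alpha^2+\mathcal E+e^{-2\theta D(t)},\qquad|c_j(t)-\bar c_j|\lesssim\alpha+\mathcal E. \tag{13}$$

Assume that the decomposition exists on $[0,T]$, and that

$$\mathcal E\le\alpha,\qquad e^{-2\theta D}\le\alpha\ \text{ on }[0,T]. \tag{14}$$

Then (12) and (13) give

$$\|\varepsilon\|+|c_j-\bar c_j|+|\dot X_j-\bar c_j|\le\delta:=C\sqrt\alpha .$$

For $\alpha$ small, the gaps grow linearly, and $e^{-\theta D(t)}\lesssim\alpha e^{-t/C}$. In particular, $D\ge d$ for a number $d$ with $e^{-\theta d}=C\alpha$.

We will show that $\mathcal E\lesssim\alpha^2$. The quantities in (14) are continuous in $T$, so this bound extends the decomposition to all times.

### 5.3 Monotonicity and the interaction estimate

**Lemma 5.2** *Let $Y$ be Lipschitz with $\beta_1\le\dot Y\le3$. Write $\rho_Y=\rho(x-Y(t))$ and $\psi_Y=\psi(x-Y(t))$. If $\alpha$ is small, then for $t\le T$,*

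$$\int\psi_Y\varepsilon^2(t)+\int_0^t\!\!\int\rho_Y\big(\varepsilon^2+\delta^{-1/2}\varepsilon^4\big)\lesssim\int\psi_Y\varepsilon^2(0)+\int_0^tS, \tag{15}$$

*where $S=\sum_k\psi(X_k-Y)n_k^2$.*

**Proof** By (7),

$$|\mathcal K_{\psi_Y}(\varepsilon)|\le\int|K'(z)|\frac{e^{\theta|z|}-1}\theta dz\int\rho_Y\varepsilon^2=(\beta_1-2s_0)\int\rho_Y\varepsilon^2 .$$

The terms of $\mathcal D[\psi_Y]$ which contain $R$ or $f$ are $O(S)$ by (12). Young's inequality for the cubic term gives

$$\mathcal D[\psi_Y]\le-s_0\int\rho_Y\varepsilon^2+C\int\rho_Y\varepsilon^4+CS. \tag{16}$$

To control the quartic term, we use a weight which depends on the solution. Let

$$H(x)=e^{-x}\mathbf 1_{x>0},\qquad V=H*\varepsilon,\qquad\Theta=\rho_Y(\delta-V).$$

Then $|V|\le\delta$. With $\Phi=\varepsilon^2+2R\varepsilon+K\varepsilon$, we have

$$V_x=\varepsilon-V,\qquad V_t=-\Phi+H*(\Phi+f),\qquad|H*(\Phi+f)|\lesssim\delta .$$

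Thus $\Theta$ is admissible in Lemma 5.1, and

$$\Theta_t=\rho_Y\big(\Phi+O(\delta)\big),\qquad\Theta_x=\rho_Y\big(-\varepsilon+O(\delta)\big).$$

In $\mathcal D[\Theta]$, the two terms $\pm2\rho_YR\varepsilon^3$ cancel, and the quartic terms have the coefficient $1-\frac43$. Therefore

$$\mathcal D[\Theta]\le-\frac13\int\rho_Y\varepsilon^4+\int\rho_Y\varepsilon^2K\varepsilon+\mathcal K_\Theta(\varepsilon)+C\delta\int\rho_Y(\varepsilon^2+|\varepsilon|^3)+C\delta S .$$

We split both nonlocal terms at $|z|=\delta$. By (5),

$$\|K\mathbf 1_{|z|<\delta}\|_{L^1}+\|zK'\mathbf 1_{|z|<\delta}\|_{L^1}\lesssim\delta^{1/2},\qquad\|K\mathbf 1_{|z|>\delta}\|_{L^2}+\|K'\mathbf 1_{|z|>\delta}\|_{L^1}\lesssim\delta^{-1/2}.$$

To estimate $\mathcal K_\Theta$, we use (7) and

$$|\Theta(x+z)-\Theta(x)|\lesssim\rho_Y(x)\big(\delta|z|e^{\theta|z|}+|V(x+z)-V(x)|\big).$$

For $|z|>\delta$, the last difference is at most $2\delta$. For $|z|<\delta$, it is at most $|z|\big(\delta+\int_0^1|\varepsilon(x+\tau z)|d\tau\big)$. Hölder's inequality now shows that both nonlocal terms are $O\big(\delta^{1/2}\int\rho_Y(\varepsilon^2+|\varepsilon|^3)\big)$. Since $|\varepsilon|^3\le\varepsilon^2+\varepsilon^4$, we arrive at

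$$\mathcal D[\Theta]\le-\frac14\int\rho_Y\varepsilon^4+C\delta^{1/2}\int\rho_Y\varepsilon^2+C\delta S. \tag{17}$$

Apply (11) to the weight $\psi_Y+\kappa\delta^{-1/2}\Theta$, which is comparable to $\psi_Y$. Choose $\kappa$ small in terms of $s_0$, and then $\delta$ small. Then (16) and (17) give (15). □

Fix $j$. In the rest of this subsection and in the next two, we work in the frame of the $j$th wave, replacing $x$ by $x+X_j(t)$. Put $y_k=X_k-X_j$, and define

$$\mathcal N(y)=\int_0^T\!\!\int\rho(x-y)\big(\varepsilon^2+\delta^{-1/2}\varepsilon^4\big),\qquad\mathcal B=\alpha^2+\sum_{k>j}\mathcal E_k+\alpha^{1/8}\mathcal E .$$

Lemma 5.2 with $Y=X_j+y$ gives

$$\mathcal N(y)\lesssim\alpha^2+\sum_{k>j}\mathcal E_k+\min(1,e^{-\theta y})\mathcal E_j+\min(1,\alpha e^{-\theta y})\mathcal E .$$

Consequently, for $r\ge0$,

$$\sup_y\mathcal N(y)\lesssim\alpha^2+\mathcal E,\qquad\mathcal N(r)\lesssim\mathcal B+e^{-\theta r}\mathcal E_j,\qquad\int_0^T\!\!\int\rho^{1/2}\varepsilon^2\lesssim\mathcal B+\mathcal E_j. \tag{18}$$

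The last bound follows by integrating $\mathcal N(y)$ against $\rho(y)^{1/2}$.

### 5.4 High frequencies

Let $\varphi,\Lambda,Z,a,L,A,\Pi$ refer to the fixed speed $\bar c_j$. Write

$$\dot X_j-2R=a+b,\qquad f=f_0+f_1,\qquad f_0=(\dot X_j-c_j)\varphi'-\dot c_j\Lambda .$$

With $\omega_k=e^{-4\theta|x-y_k|}$, we have

$$|b|\lesssim\delta+\sum_{k\ne j}\omega_k,\qquad|b_x|\lesssim\delta\rho+\sum_{k\ne j}\omega_k,\qquad|f_1|\lesssim\delta n_j\omega_j+\sum_{k\ne j}n_k\omega_k. \tag{19}$$

**Lemma 5.3** *There are finitely many functions $\zeta_l\in C_c^\infty(\mathbb R)$, independent of $\alpha$ and $T$, such that*

$$\mathcal E_j\lesssim\mathcal B+\sum_l\int_0^T|\langle\varepsilon,\zeta_l\rangle|^2dt .$$

**Proof** We use (11) with the weight $\Theta=a\psi$, carried along with the wave. The coefficient of $\varepsilon^2$ in $\mathcal D[\Theta]$ is

$$-(a+b)\Theta'+(a+b)_x\Theta=-a^2\rho-b\Theta'+b_x\Theta .$$

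The leading term is negative, although $a'$ is not small. This is the reason for including the factor $a$.

We have $|\Theta'|\lesssim\rho$ and $\Theta\lesssim\psi$. By (19), the terms containing $b$ or $f_1$ are $O\big(\delta n_j^2+\sum_{k\ne j}\psi(y_k)n_k^2\big)$, and their time integral is $O(\mathcal B)$. The cubic term contributes

$$\int_0^T\!\!\int\rho|\varepsilon|^3\le\delta^{1/4}\mathcal N(0)\lesssim\mathcal B .$$

For the term containing $f_0$, we use (12) and Young's inequality. Since $\inf a>0$, we obtain

$$\mathcal E_j\lesssim\mathcal B+\int_0^T\Big(|\mathcal K_\Theta(\varepsilon)|+|\langle\varepsilon,\Theta\varphi'\rangle|^2+|\langle\varepsilon,\Theta\Lambda\rangle|^2\Big)dt .$$

The three forms in the integrand are compact on $L^2(\rho^{1/2}dx)$. Indeed, in terms of $\rho^{1/4}\varepsilon$, the kernel of $\mathcal K_\Theta$ is bounded by $C|zK'(z)|e^{2\theta|z|}\rho(x)^{1/2}$, where $z=x-y$. By Schur's test, it is a norm limit of Hilbert–Schmidt kernels.

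Hence, for each $\kappa>0$, the integrand is at most

$$\kappa\int\rho^{1/2}\varepsilon^2+\sum_l|\langle\varepsilon,\zeta_l\rangle|^2$$

for finitely many test functions $\zeta_l$. We choose $\kappa$ small and use the last bound in (18). □

### 5.5 Low frequencies

**Lemma 5.4** *If $\alpha$ is sufficiently small, then $\mathcal E_j\lesssim\mathcal B$.*

**Proof** Let $\chi$ be a fixed smooth cutoff, translated so that $\chi=1$ for $x\le r$ and $\chi=0$ for $x\ge r+1$. We take $r$ to the right of the supports of the $\zeta_l$, and $\alpha$ so small that $r+1\le d/2$. Implicit constants will not depend on $r$ until it is fixed at the end.

In the moving frame, (10) reads

$$\varepsilon_t=\partial_x(L\varepsilon+g)+f,\qquad g=b\varepsilon-\varepsilon^2.$$

Hence $v=\partial^{-1}(\chi\varepsilon)$ is a weakly continuous $\mathcal X_\gamma$-valued solution of

$$v_t=Av+(\dot X_j-c_j)\varphi+\dot c_jZ+\chi g+\partial^{-1}h, \tag{20}$$

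where

$$h=-\chi'g-\chi'a\varepsilon+[\partial_xK,\chi]\varepsilon+(\chi-1)f_0+\chi f_1 .$$

The nonlinearity appears in (20) without a derivative. We claim that

$$\int_0^T\big(\|\chi g\|_\gamma^2+\|h\|_\gamma^2\big)dt\lesssim e^{2\gamma r}\mathcal B+e^{-\theta r/2}\mathcal E_j. \tag{21}$$

*The terms containing $g$.* By (19), $b=O(\delta)$ on $[-d/2,r+1]$. Further to the left, $b$ is bounded and $e^{2\gamma x}\le e^{-\gamma d}\lesssim\alpha^{1/4}$. The integral of $\varepsilon^4$ over $[0,T]$ times a unit interval is $O(\delta^{1/2}\sup\mathcal N)$. Summing over unit intervals, these terms contribute

$$O\big(e^{2\gamma r}\alpha^{1/4}\sup\mathcal N\big)=O(e^{2\gamma r}\mathcal B).$$

*The cutoff terms.* The commutator has the kernel $K'(x-y)(\chi(y)-\chi(x))$. On its support, $|x-r|$ and $|y-r|$ are at most $|z|+1$, where $z=x-y$. After multiplication by $e^{\gamma x}$, it is therefore bounded by

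$$Ce^{\gamma r}|zK'(z)|e^{2\theta|z|}\rho(y-r)^{1/2}.$$

By Young's inequality, this term and $\chi'a\varepsilon$ contribute $O(e^{2\gamma r}\mathcal N(r))$. This is within (21) by (18), since $2\gamma-\theta=-\theta/2$.

*The terms containing $f$.* By (12) and (19),

$$\|(\chi-1)f_0+\chi f_1\|_\gamma\lesssim(e^{-\theta r}+\delta)n_j+\alpha^{1/4}\sum_{k<j}n_k+e^{\gamma r}\sum_{k>j}n_k .$$

This completes the proof of (21).

The projection $\Pi$ annihilates $\varphi$ and $Z$, and $\|v(0)\|_\gamma\lesssim e^{\gamma r}\alpha$. By Duhamel's formula and Corollary 4.4, $\int_0^T\|\Pi v\|_\gamma^2dt$ is also bounded by a multiple of the right-hand side of (21).

It remains to estimate $(I-\Pi)v$. We have $\langle\varphi,\varphi'\rangle=0$, $\langle\varphi,\varphi''\rangle\ne0$ and $\langle Z,\varphi'\rangle\ne0$. Therefore

$$\|v\|_\gamma\lesssim\|\Pi v\|_\gamma+|\langle v,\varphi'\rangle|+|\langle v,\varphi''\rangle|.$$

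By the orthogonality conditions, the last two terms equal $|\langle\varepsilon,\chi\varphi-R_j\rangle|$ and $|\langle\varepsilon,\chi\varphi'-\partial_xR_j\rangle|$. Both are $O((\delta+e^{-\theta r})n_j)$.

Finally, $\langle\varepsilon,\zeta_l\rangle=-\langle v,\zeta_l'\rangle$. Lemma 5.3 now yields

$$\mathcal E_j\le Ce^{2\gamma r}\mathcal B+Ce^{-\theta r/2}\mathcal E_j .$$

Since $\mathcal E_j$ is finite, fixing $r$ sufficiently large proves the lemma. □

### 5.6 Proof of Theorem 1.4

Lemma 5.4 states that

$$\mathcal E_j\lesssim\alpha^2+\sum_{k>j}\mathcal E_k+\alpha^{1/8}\mathcal E .$$

Induction downwards from $j=N$ gives $\mathcal E\lesssim\alpha^2+\alpha^{1/8}\mathcal E$, and hence $\mathcal E\lesssim\alpha^2$. This improves (14). The decomposition is therefore global, and we have the local energy decay estimate

$$\sum_j\int_0^\infty n_j^2\,dt\lesssim\alpha^2. \tag{22}$$

By (12) and (22), $\dot c_j$ is integrable and $\dot X_j-c_j$ is square integrable. So $c_j(t)$ has a limit $c_j^+$, and $X_j(t)/t\to c_j^+$. The bound on $c_j^+-\bar c_j$ and the uniform $L^2$ bound follow from (13).

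For the convergence, return to the original frame and let $t_1>0$. Apply Lemma 5.2 on $[0,t_1]$ with $Y(t)=\beta t_1-\beta_1(t_1-t)$. This gives

$$\int_{x>\beta t_1}\varepsilon^2(t_1)\,dx\lesssim\int\psi\big(x-(\beta-\beta_1)t_1\big)\varepsilon^2(0)\,dx+\sum_k\int_0^\infty\psi\big(X_k(t)-\beta_1t-(\beta-\beta_1)t_1\big)n_k^2\,dt .$$

By (22) and dominated convergence, the right-hand side tends to zero as $t_1\to\infty$. Since $\varphi_{c_j(t)}\to\varphi_{c_j^+}$ in $L^2$, the proof is complete. □

## Appendix

## A Existence of dissipative solutions

We prove the first statement of Proposition 1.1. Let $M=\|u_0\|$ and $0<\nu\le1$. Let $u=u^\nu$ be the global smooth solution of

$$u_t+(Ku+u^2)_x=\nu u_{xx}$$

with a mollification of $u_0$ as datum. Since $K\partial_x$ is a skew-adjoint multiplier, it is constructed as for the viscous Burgers equation, and

$$\|u(t)\|^2+2\nu\int_0^t\|u_x\|^2\le M^2 .$$

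For $0<h\le1$, let $J_h$ be convolution with $e^{-|x|/h}/(2h)$. Put

$$V=\big(\tfrac12\operatorname{sgn}(x)e^{-|x|/h}\big)*u,\qquad D_h=\iint J_h(x-y)\big(u(x)-u(y)\big)^4dx\,dy .$$

Then $|V|\le h^{1/2}M$, $V_x=(1-J_h)u$ and $V_t=-(1-J_h)(u^2+Ku-\nu u_x)$. Symmetrization gives

$$\frac43\int u^3(1-J_h)u-\int u^2(1-J_h)u^2=\frac16D_h .$$

Therefore

$$\frac d{dt}\int Vu^2=\frac16D_h-\int u^2(1-J_h)Ku+\mathcal K_V(u)+\nu\int\big(u^2(1-J_h)u_x-2V_xuu_x-2Vu_x^2\big).$$

The multiplier $(1-J_h)K$ has norm $O(h^{1/2})$ on $L^2$. Also,

$$|V(x+z)-V(x)|\lesssim\min\big(h^{1/2}M,\ |z|^{3/4}\|u\|_{L^4}\big).$$

Splitting (7) at $|z|=h^{2/3}$ gives $|\mathcal K_V(u)|\lesssim h^{1/6}M^2(M+\|u\|_{L^4})$. The viscous terms are $O(\nu\|u_x\|\|u\|_{L^4}^2+\nu h^{1/2}M\|u_x\|^2)$.

Write $I=\int_0^T\|u\|_{L^4}^4dt$. Jensen's inequality and integration in time give

$$\int_0^T\|u-J_hu\|_{L^4}^4dt\le\int_0^TD_h\,dt\le C(M,T)\,(h^{1/6}+\nu^{1/2})(1+I^{1/2}). \tag{23}$$

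Since $\|J_1u\|_{L^4}\lesssim M$, the choice $h=1$ bounds $I$ independently of $\nu$.

For fixed $h$, the family $J_hu^\nu$ is bounded in $L^\infty(0,T;H^1)$, and its time derivatives are bounded in $L^\infty(0,T;H^{-2})$. It is thus precompact in $L^4_{loc}$. By (23), a sequence $u^{\nu_n}$ with $\nu_n\to0$ converges in $L^4_{loc}([0,\infty)\times\mathbb R)$. After passing to a subsequence, it also converges weakly in $L^2$, locally uniformly in time.

The viscous solutions satisfy (4) up to the term $\nu\iint\Theta_{xx}u^2$, which tends to zero. For compactly supported $\Theta$, the form $\mathcal K_\Theta$ is compact on $L^2$ by the argument in Lemma 5.3, so it passes to the limit. The limit is a dissipative solution. □

## References

1. Bressan, A., Nguyen, K.T.: Global existence of weak solutions for the Burgers–Hilbert equation. SIAM J. Math. Anal. 46 (2014)
2. Cadiot, M.: Constructive proofs of existence and stability of solitary waves in the Whitham and capillary-gravity Whitham equations. arXiv:2403.18718
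3. Charalampidis, E.G., Hur, V.M.: Numerical bifurcation and stability for the capillary-gravity Whitham equation. arXiv:2102.01905
4. Cuccagna, S., Del Santo, D., Maeda, M.: The virial–Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation. arXiv:2610.41549
5. Ehrnström, M., Groves, M.D., Wahlén, E.: On the existence and stability of solitary-wave solutions to a class of evolution equations of Whitham type. Nonlinearity 25 (2012)
6. Ehrnström, M., Mæhlen, O.I.H., Varholm, K.: On the precise cusped behaviour of extreme solutions to Whitham-type equations. arXiv:2302.08856
7. Ehrnström, M., Nik, K., Walker, C.: A direct construction of a full family of Whitham solitary waves. Proc. Amer. Math. Soc. 151 (2023)
8. Ehrnström, M., Wahlén, E.: On Whitham's conjecture of a highest cusped wave for a nonlocal dispersive equation. Ann. Inst. H. Poincaré C 36 (2019)
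9. Frank, R.L., Lenzmann, E., Silvestre, L.: Uniqueness of radial solutions for the fractional Laplacian. Comm. Pure Appl. Math. 69 (2016)
10. Goldman, M., Josien, M., Otto, F.: New bounds for the inhomogenous Burgers and the Kuramoto–Sivashinsky equations. arXiv:1503.06059
11. Golse, F., Perthame, B.: Optimal regularizing effect for scalar conservation laws. Rev. Mat. Iberoam. 29 (2013)
12. Hur, V.M.: Wave breaking in the Whitham equation. Adv. Math. 317 (2017)
13. Kato, T.: Perturbation Theory for Linear Operators, 2nd edn. Springer (1976)
14. Klein, C., Linares, F., Pilod, D., Saut, J.-C.: On Whitham and related equations. Stud. Appl. Math. 140 (2018)
15. Mæhlen, O.I.H., Xue, J.: One-sided Hölder regularity of global weak solutions of negative order dispersive equations. arXiv:2107.01039
16. Martel, Y.: Linear problems related to asymptotic stability of solitons of the generalized KdV equations. SIAM J. Math. Anal. 38 (2006)
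17. Martel, Y., Merle, F.: Asymptotic stability of solitons of the gKdV equations with general nonlinearity. Math. Ann. 341 (2008)
18. Martel, Y., Merle, F., Tsai, T.-P.: Stability and asymptotic stability in the energy space of the sum of N solitons for subcritical gKdV equations. Comm. Math. Phys. 231 (2002)
19. Merle, F., Vega, L.: $L^2$ stability of solitons for KdV equation. Int. Math. Res. Not. (2003)
20. Miller, J.R., Weinstein, M.I.: Asymptotic stability of solitary waves for the regularized long-wave equation. Comm. Pure Appl. Math. 49 (1996)
21. Mizumachi, T.: Asymptotic stability of lattice solitons in the energy space. Comm. Math. Phys. 288 (2009)
22. Pego, R.L., Sun, S.-M.: Asymptotic linear stability of solitary water waves. Arch. Ration. Mech. Anal. 222 (2016)
23. Pego, R.L., Weinstein, M.I.: Eigenvalues, and instabilities of solitary waves. Philos. Trans. Roy. Soc. London A 340 (1992)
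24. Pego, R.L., Weinstein, M.I.: Asymptotic stability of solitary waves. Comm. Math. Phys. 164 (1994)
25. Prüss, J.: On the spectrum of $C_0$-semigroups. Trans. Amer. Math. Soc. 284 (1984)
26. Stefanov, A., Wright, J.D.: Small amplitude traveling waves in the full-dispersion Whitham equation. J. Dynam. Differential Equations 32 (2020)
27. Truong, T., Wahlén, E., Wheeler, M.H.: Global bifurcation of solitary waves for the Whitham equation. Math. Ann. 383 (2022)
28. Whitham, G.B.: Variational methods and applications to water waves. Proc. Roy. Soc. London A 299 (1967)
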